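\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\hypersetup{colorlinks=true, linkcolor=black}

\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dlog}{dlog}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\KK}{\mathbb K}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\rddown}[1]{\left\lfloor{#1}\right\rfloor}

\begin{document}

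\title[Finite generation for 4-folds and abundant pairs]{Finite generation of the log canonical ring for 4-folds and abundant pairs in char $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every smooth projective fourfold over an algebraically closed field of any positive characteristic has finitely generated canonical ring. More generally, let $(X,B)$ be a projective klt pair of dimension $n$ whose log canonical thresholds are positive, for instance one with a log resolution. Its log canonical ring is finitely generated if $n\leq 4$, if $\kappa\geq n-2$, or if $K_X+B$ is abundant. No bigness or nefness is assumed.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Throughout, $k$ is an algebraically closed field of arbitrary characteristic $p>0$, and boundaries have rational coefficients.

In characteristic zero the following statement is a theorem. It is proved in \cite{BCHM} when $K_X+B$ is big, and the canonical bundle formula of \cite{FM} reduces the general case to that one.

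\begin{conj}[Finite generation]\label{conj}
For every projective klt pair $(X,B)$ over $k$, the ring
$$R(K_X+B)=\bigoplus_{m\geq 0} H^0(X,\rddown{m(K_X+B)})$$
is a finitely generated $k$-algebra.
\end{conj}

For threefolds with $p>5$ this is due to Birkar \cite{Birkar} when $K_X+B$ is big, building on Hacon and Xu \cite{HX}, and to Waldron \cite{Waldron} in general. Z.~Xu \cite{XuNote} extended it to log canonical threefolds with $p>3$. Proofs of threefold log abundance have since been completed, starting from \cite{XuAb}, in the preprints \cite{BWX} for $p>42$ and \cite{OAI} for $p>3$. For fourfolds, parts of the LMMP are available when $p>5$ if one assumes resolution of singularities \cite{HW,WaldronCone}. We know of no published proof of Conjecture \ref{conj} even for smooth fourfolds.

Since resolution is not known in the dimensions we consider, we isolate the one consequence of it which we need.

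\begin{defn}
A projective klt pair $(X,B)$ has \emph{positive thresholds} if for every effective Cartier divisor $N$ there is $\eps>0$ such that $(X,B+\eps N)$ is log canonical.
\end{defn}

This holds whenever $(X,B)$ has one log resolution. So it holds for smooth $X$ with $B=0$, and for all klt pairs of dimension at most $3$ \cite{CP}. It also holds for strongly $F$-regular pairs \cite{HaW}.

\begin{thm}\label{fingen}
Let $(X,B)$ be a projective klt pair of dimension $n$ over $k$ with positive thresholds. If $n\leq 4$, or if $\kappa(X,K_X+B)\geq n-2$, then $R(K_X+B)$ is finitely generated.
\end{thm}

In particular the canonical ring of every smooth projective fourfold is finitely generated. The case $n=3$, $p>5$ is the main theorem of \cite{Waldron}.

The usual canonical bundle formula is not available in characteristic $p$ (see \cite{Witaszek}), so the intermediate Kodaira dimensions cannot be reduced to the big case as in \cite{FM}. We deduce Theorem \ref{fingen} from a statement which treats all Kodaira dimensions together. Call a $\Q$-Cartier divisor of Kodaira dimension $\kappa\geq 0$ \emph{abundant} if a Cartier multiple $D$ of it satisfies $h^0(X,G+mD)=O(m^\kappa)$ for every Cartier divisor $G$. Such a divisor need not be nef.

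\begin{thm}\label{abundant}
Let $(X,B)$ be a projective klt pair of any dimension over $k$ with positive thresholds. If $K_X+B$ is abundant then $R(K_X+B)$ is finitely generated.
\end{thm}

This falls short of Conjecture \ref{conj} in two ways. We do not prove that every klt pair has positive thresholds, and we do not remove the abundance hypothesis. The resolution and abundance conjectures predict that both are automatic when $\kappa\geq 0$. For smooth varieties the first case we leave open is $n=5$, $\kappa=2$.

The proof runs no LMMP on $X$. In place of a canonical bundle formula we prove an Izumi type inequality for filtrations of the log canonical ring (Proposition \ref{key}), using the Cartier operator on $X$. Combined with a count of jets at the generic point, it shows that the ring is the section ring of a nef divisor $P$ on a model of the base of the Iitaka fibration. A second application separates points in the total space of $\OO(-P)$, and semi-ampleness of $P$ then follows from theorems of Keel and Koll\'ar.

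Several ideas are borrowed. Log discrepancies of arbitrary valuations were studied through differential forms by Temkin \cite{Temkin} and through Cartier operators by Canton \cite{Canton}. The filtration attached to two valuations comes from C.~Xu and Zhuang \cite{XZ}, and the use of an auxiliary ample divisor is suggested by Siu's proof of invariance of plurigenera \cite{Siu}. Our semi-ampleness criterion is modelled on Keel's criterion over finite fields \cite{KeelPush}. Other sources are indicated where they are used.

\section{Preliminaries}

We always write $q=p^e$ with $e\geq 1$. Valuations are real valued and trivial on $k$. For a divisor $G$ on a normal variety $X$ we regard $H^0(X,G)$ as a subspace of $k(X)$. If $X$ is projective and $G$ is $\Q$-Cartier, $w(G)$ denotes the value of $w$ on a local equation of $G$ at the centre of $w$.

\subsection{Log discrepancies}

Let $F$ be a function field of transcendence degree $n$ over $k$. We call a valuation \emph{divisorial} if it is a non-negative multiple of $\ord_E$ for a prime divisor $E$ on a normal model of $F$. By the Zariski--Abhyankar characterisation, this property is preserved by finite extensions of $F$ and by restriction to subfields containing $k$.

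A \emph{$p$-basis} of $F$ is a tuple $g=(g_1,\dots,g_n)$ with $dg:=dg_1\wedge\dots\wedge dg_n\neq 0$. Put $\dlog g=dg/(g_1\cdots g_n)$. For each $q$, every $f\in F$ has a unique expansion
$$f=\sum_{\beta\in\{0,\dots,q-1\}^n}f_\beta^{\,q}\,g^\beta .$$
We call the $f_\beta$ the \emph{components} of $f$. The Cartier operator $\CC$ on $\Omega^n_F$ is independent of $g$, and satisfies
\begin{equation}\label{components}
f_\beta\dlog g=\CC^e(fg^{-\beta}\dlog g).
\end{equation}

For a valuation $w$ and $\omega\in\Omega^n_F$ put
$$a_w(\omega)=\sup_g\, w(\omega/\dlog g),$$
the supremum being over all $p$-bases. If $w=\ord_E$, this is one more than the order of vanishing of $\omega$ along $E$. The supremum is then attained when $g_1$ is a uniformiser and the other $g_i$ reduce to a $p$-basis of $k(E)$. For such $g$ we have $w(f)=\min_\beta w(f_\beta^qg^\beta)$. Hence for divisorial $w$,
\begin{equation}\label{cartier}
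a_w(\CC^e\omega)\geq a_w(\omega)/q.
\end{equation}
If $w$ is divisorial and $g$ is any $p$-basis with all $w(g_i)\geq 0$, then \eqref{components} and \eqref{cartier} give
\begin{equation}\label{compbound}
w(f_\beta)\geq w(f)/q-(1-1/q)\,a_w(dg).
\end{equation}
All of this remains true with any perfect field in place of $k$.

Now let $(X,B)$ be a projective pair with function field $F$. Fix $\omega\neq 0$, and put $K_X=\Div\omega$ and $\Tr(f)=\CC(f\omega)/\omega$. By \eqref{cartier}, for every integral divisor $G$,
\begin{equation}\label{trace}
\Tr^e H^0(X,qG+(1-q)K_X)\subset H^0(X,G).
\end{equation}
The number $A(w)=a_w(\omega)-w(K_X+B)$ does not depend on $\omega$. For divisorial $w$ it is the usual log discrepancy. We measure degrees of divisors in a fixed projective embedding of $X$.

\begin{lem}\label{uniform}
If $(X,B)$ has positive thresholds, there is a constant $C_0$ such that
\begin{equation}\label{alpha}
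w(N)\leq C_0\deg(N)\,A(w)
\end{equation}
for all effective Cartier divisors $N$ and all divisorial $w$. Having positive thresholds is preserved by extensions of the algebraically closed ground field.
\end{lem}

\begin{proof}
Take a finite separable linear projection $\pi:X\to\PP^n$, and take $\omega$ pulled back from $\PP^n$. Choose an effective Cartier divisor $N_0\geq K_X+B-\pi^*K_{\PP^n}$, and $C_1$ such that $w(N_0)\leq C_1A(w)$ for all divisorial $w$. Let $w_0$ be the restriction of $w$ to $k(\PP^n)$. A $p$-basis of $k(\PP^n)$ is one of $F$, so
$$A_{\PP^n}(w_0)\leq A(w)+w(N_0)\leq(1+C_1)A(w).$$
We may assume $N\neq 0$. Let $h$ be an equation of $\pi_*N$ in affine coordinates $x$ whose origin lies in the centre of $w_0$, and take $\deg N<q\leq p\deg N$. For a suitable monomial $x^\gamma$, the form $\CC^e(hx^\gamma dx)$ generates $\Omega^n$ at the origin. So \eqref{cartier} gives $w_0(h)\leq qA_{\PP^n}(w_0)$. As $N\leq\pi^*\pi_*N$, this proves \eqref{alpha}.

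Let $w'$ be a divisorial valuation over a larger algebraically closed field. It is defined over a finitely generated extension of $k$, so $w=w'|_F$ is divisorial. The definition of $a_w$ gives $A(w)\leq A(w')$. Thus $w'(N_0)\leq C_1A(w')$, which is all that the first paragraph used.
\end{proof}

\subsection{Section rings}\label{rings}

Let $D$ be a Cartier divisor of Kodaira dimension $\kappa\geq 1$ on a normal projective variety $X$ with function field $F$. Replace $D$ by a divisor linearly equivalent to a multiple of it, so that $D$ is effective and $H^0(X,D)$ generates the field $F_0$ generated by all the $H^0(X,mD)$. Put
$$S=\bigoplus_{m\geq 0}H^0(X,mD)\,t^m,\qquad M(G)=\bigoplus_{m\geq 0}H^0(X,G+mD)\,t^m .$$
Then $\Frac S=F_0(t)$. The field $F_0$ is algebraically closed in $F$: if $\sum_{i\leq l} a_ih^i=0$ with $a_i\in H^0(X,mD)$ and $a_l\neq0$, then $a_lh\in H^0(X,mD)$. Every element of $F_0$ is a ratio of two sections of some $mD$. Hence
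\begin{equation}\label{moves}
\text{a non-trivial valuation of $F_0$ is non-constant on some }H^0(X,mD)\setminus\{0\}.
\end{equation}

\begin{lem}\label{base}
There is a normal projective model $Z$ of $F_0$ and an effective $\Q$-divisor $D_Z$ on $Z$ such that $H^0(Z,mD_Z)=H^0(X,mD)$ for all $m\geq0$. For every divisor $N$ on $Z$ we have $H^0(Z,mD_Z-N)\neq 0$ when $m\gg0$.
\end{lem}

\begin{proof}
For any normal projective model $Z$, all but finitely many prime divisors of $X$ either dominate $Z$ or map onto a divisor. The others restrict to divisorial valuations of $F_0$, so after blowing up $Z$ there are no exceptions. Let $f:X'\to Z$ be a morphism from a normal projective model $X'$ over $X$, and denote the pullback of $D$ again by $D$. For a prime divisor $\Gamma\subset Z$ put
$$d_\Gamma=\min_E\,\ord_E(D)/e_E,$$
where $E$ runs over the prime divisors of $X'$ dominating $\Gamma$ and $\ord_E|_{F_0}=e_E\ord_\Gamma$. Then $D_Z=\sum d_\Gamma\Gamma$ has the first property. The second follows from \eqref{moves}.
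\end{proof}

\begin{lem}\label{free}
The following are equivalent:
\begin{enumerate}
\item $D$ is abundant;
\item for every Cartier divisor $G$, the $F_0$-span $V_G\subset F$ of the spaces $H^0(X,G+mD)$ is finite dimensional;
\item for every Cartier divisor $G$ there is an injective $S$-linear map $M(G)\to S^l$, for some $l$, which raises degrees by a constant $m'\geq0$.
\end{enumerate}
\end{lem}

\begin{proof}
If $H^0(X,G+m_0D)$ contains $l$ elements independent over $F_0$, then $h^0(G+(m_0+m)D)\geq l\,h^0(mD)$. So (1) implies (2). Clearly (3) implies (1).

Assume (2) and keep the notation of the previous proof. Fix a basis $h_1,\dots,h_l$ of $V_G$. We claim that there are integers $c_\Gamma$, almost all zero, such that
$$\ord_\Gamma(a_i)\geq-md_\Gamma-c_\Gamma\quad\text{whenever }\textstyle\sum a_ih_i\in H^0(X,G+mD),\ a_i\in F_0 .$$
For some $m_0$ the $h_i$ lie in the generic fibre of $f_*\OO_{X'}(G+m_0D)$. Over a dense open subset of $Z$ they are part of a basis of this sheaf, and $G$ and $D$ have no vertical components. We may take $c_\Gamma=0$ for all $\Gamma$ meeting this open set.

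For each remaining $\Gamma$ choose $E$ computing $d_\Gamma$, and let $\hat F_0\subset\hat F$ be the completions for $\ord_E$. The extension $\hat F_0/F_0$ is separable by excellence, and $F_0$ is algebraically closed in $F$. So $F\otimes_{F_0}\hat F_0$ is a domain. Its Noetherian subring $\OO_{X',E}\otimes_{\OO_{Z,\Gamma}}\hat\OO_{Z,\Gamma}$ therefore embeds in $\hat\OO_{X',E}$, by Krull's intersection theorem. Thus the $h_i$ are independent over $\hat F_0$ in $\hat F$. Norms on a finite dimensional space over a complete field are equivalent, so $\ord_E(\sum a_ih_i)-e_E\min_i\ord_\Gamma(a_i)$ is bounded. This proves the claim.

Now choose $0\neq b\in H^0(Z,m'D_Z-\sum c_\Gamma\Gamma)$, and send $(\sum a_ih_i)t^m$ to $(ba_it^{m+m'})_i$.
\end{proof}

After passing to a further multiple we assume that $D_Z$ is integral. Put $d=\kappa+1$. Choose a $p$-basis $g$ of $F_0$ inside $H^0(X,D)$, and let $x=(t,g_1t,\dots,g_\kappa t)$. This is a $p$-basis of $\Frac S$ consisting of elements of $S_1$. Components of elements of $\Frac S$ will always be taken with respect to $x$. The next lemma provides a test element in the sense of tight closure theory.

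\begin{lem}\label{test}
There are $m_1\geq d$ and $0\neq c\in S_{m_1}$ such that $cf_\beta\in S$ for all $f\in S$, all $q$ and all $\beta$.
\end{lem}

\begin{proof}
We may assume $f$ is homogeneous. Then $f_\beta$ is zero or homogeneous of degree $(\deg f-|\beta|)/q>-d$. For each prime divisor $\Gamma\subset Z$ define a divisorial valuation by $v_\Gamma(\sum h_mt^m)=\min(\ord_\Gamma h_m+md_\Gamma)$. Then $S$ is the subring of $F_0[t]$ on which all $v_\Gamma$ are non-negative. By \eqref{compbound}, $v_\Gamma(f_\beta)$ has a lower bound depending only on $\Gamma$. For almost all $\Gamma$ we have $a_{v_\Gamma}(dx)=1$, and then $v_\Gamma(f_\beta)$ is an integer greater than $-1$. So the last statement of Lemma \ref{base} provides $c$.
\end{proof}

\subsection{Semi-ample line bundles}

\begin{thm}[{\cite[0.2, 1.4, 2.10]{Keel}}]\label{keel}
Let $L$ be a nef line bundle on a projective scheme $V$ over $k$. Each of the following implies that $L$ is semi-ample.
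\begin{enumerate}
\item $L$ is semi-ample on $V_{\mathrm{red}}$.
\item $L$ is semi-ample on $\mathbb E(L)$, the closure of the union of the subvarieties on which $L$ is not big.
\item $V$ is a normal variety and $L$ becomes semi-ample on a projective variety surjecting onto $V$.
\end{enumerate}
\end{thm}

If $V$ is a variety and $L$ is big then $\mathbb E(L)\neq V$, by Kodaira's lemma.

\begin{thm}[{\cite[Theorem 6]{Kollar}}]\label{quotient}
A finite set theoretic equivalence relation on a reduced scheme $U$ of finite type over $k$ has a geometric quotient. In particular there is a finite surjection from $U$ to an algebraic space which is constant on equivalence classes.
\end{thm}

If $U$ is affine then so is the quotient, by Chevalley's theorem \cite[III.4.1]{Knutson}. We will also need the following standard estimate.

\begin{lem}\label{mult}
Let $\Gamma$ be an integral curve in a smooth projective variety. There is a constant $b_\Gamma>0$ such that for all effective divisors $N$ and closed points $y,y'\in\Gamma$,
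$$N\cdot\Gamma\geq\mult_y\Gamma\cdot\mult_yN-b_\Gamma\mult_{y'}N.$$
\end{lem}

\begin{proof}
Let $\mu\leq\mult_{y'}N$ be the least multiplicity of $N$ at a closed point of $\Gamma$. The $\mu$-jet of the equation of $N$ is a non-zero section of $(\mathrm{Sym}^\mu\Omega^1\otimes\OO(N))|_\Gamma$. Its coefficients are Hasse derivatives of order $\mu$, so they vanish at $y$ to order at least $\mult_yN-\mu$. On the normalisation of $\Gamma$, embed the pullback of $\Omega^1$ as a subbundle of a sum of copies of a line bundle $\mathcal A$. We get $N\cdot\Gamma+\mu\deg\mathcal A\geq\mult_y\Gamma\,(\mult_yN-\mu)$.
\end{proof}

\section{Filtrations}

In this section $(X,B)$ is a projective klt pair of dimension $n$ with positive thresholds, and $F=k(X)$. The valuations we construct need not be divisorial, so we first extend Lemma \ref{uniform}. The finite dimensional space in Step 2 is the one familiar from Christol's theorem \cite{Christol}.

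\begin{prop}\label{approx}
Let $w$ be a valuation of $F$ such that $w(\Tr f)-w(f)/p$ is bounded below on $F^\times$. Then \eqref{alpha} holds for $w$.
\end{prop}

\begin{proof}
We may assume $w$ is non-trivial. Fix $N$ and $\eps>0$.
\smallskip

\textit{Step 1}: There is a $p$-basis $g$ with $w(f_\beta^qg^\beta)\geq w(f)-q\eps$ for all $f$, $q$ and $\beta$.
\smallskip

Every $F^p$-linear map $F\to F^p$ has the form $f\mapsto\Tr(hf)^p$, and so is continuous for $w$. Hence $F^p$-subspaces of $F$ are closed. So given a field $F^p\subset F'\subsetneq F$ and $\delta>0$, we can find $h\notin F'$ with $w(h-a)\leq w(h)+\delta$ for all $a\in F'$. The same inequality holds for $a$ in the completion $\hat F'$. It also holds for $a$ algebraic of degree less than $p$ over $\hat F'$. Indeed $h$ is purely inseparable over $\hat F'$, so all conjugates of $a$ are equally close to $h$, and their mean lies in $\hat F'$ and is at least as close.

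For such $a$ we therefore have $w(h-a)\leq\min(w(h),w(a))+\delta$. Factorising polynomials gives
$$w\Big(\sum_{i<p}a_ih^i\Big)\leq\min_iw(a_ih^i)+(p-1)\delta\qquad(a_i\in F').$$
Start from $F'=F^p$ and adjoin $n$ such elements in turn, with $\delta$ small. We obtain $g$ with $w(f_\beta^pg^\beta)\geq w(f)-\eps$. On iterating the expansion $e$ times the total loss is $(1+p+\dots+p^{e-1})\eps\leq q\eps$.
\smallskip

\textit{Step 2}: We approximate $w$ by a divisorial valuation $w'$.
\smallskip

Write $N$ and a multiple of $K_X+B$ as differences of very ample divisors, chosen independently of $\eps$. Let $\Phi\subset F^\times$ be a finite set which generates $F$ and contains the $g_i$, the function $\omega/\dlog g$, and bases of sections of these very ample divisors. Then a valuation within $\eps$ of $w$ on $\Phi$ is within $2\eps$ of $w$ on $N$ and on $K_X+B$.

Let $\Sigma$ be a reduced divisor on $X$ containing all zeros and poles of $\dlog g$ and of the elements of $\Phi$. By \eqref{components} and \eqref{cartier} with $q=p$, passing to a component creates no poles outside $\Sigma$, and takes poles of order at most $l$ along $\Sigma$ to poles of order at most $l/p+O(1)$. So for large $l$ the finite dimensional space $U=H^0(X,l\Sigma)$ contains $\Phi$, and contains all components of its elements, for every $q$. Choose a basis of $U$ adapted to the filtration defined by $w$.

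There is a $\Q$-valued divisorial valuation $w'$ within $\eps$ of $w$ on this basis and on $\Phi$. To see this, call these finitely many functions $h_i$, fix $\pi\in F^\times$ with $w(\pi)>0$, and choose close rational bounds $a_i/b\leq w(h_i)/w(\pi)\leq a_i'/b$. Take a normal finitely generated subring of the valuation ring of $w$, with fraction field $F$, containing $\pi$, $h_i^b/\pi^{a_i}$ and $\pi^{a_i'}/h_i^b$. A suitable multiple of the order along a component of $\{\pi=0\}$ will do. By the choice of basis, $w'\geq w-\eps$ on all of $U$.
\smallskip

\textit{Step 3}: We modify $w'$ so as to control its log discrepancy.
\smallskip

Let $\theta:F\to F[[\tau_1,\dots,\tau_n]]$ be the Taylor homomorphism, determined by $\theta(g_i)=g_i(1+\tau_i)$ and $\theta(f)\equiv f$ modulo $(\tau)$. For $\gamma\neq0$ choose $|\gamma|<q\leq p|\gamma|$. The coefficient of $\tau^\gamma$ in $\theta(f)$ is $\theta_\gamma(f)=\sum_\beta\binom{\beta}{\gamma}f_\beta^qg^\beta$. For $f\in\Phi$, Steps 1 and 2 give
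$$w'(\theta_\gamma f)\geq w(f)-(n+2)q\eps\geq w'(f)-(n+3)p\eps|\gamma| .$$
Pick a rational $\rho$ with $(n+3)p\eps<\rho<(n+4)p\eps$. Then $\theta(k[\Phi])$ lies in the ring of series $\sum a_\gamma\tau^\gamma$ with $w'(a_\gamma)+\rho|\gamma|\to\infty$. This ring carries the Gauss valuation $\min_\gamma(w'(a_\gamma)+\rho|\gamma|)$. Pulling back by $\theta$ gives a valuation $v$ of $F$ which agrees with $w'$ on $\Phi$. It is divisorial, because the Gauss valuation is divisorial on $F(\tau)$ and the compositum of $F(\tau)$ and $\theta(F)$ is finite over $F(\tau)$.

Under $\theta$, the derivation $\partial_i=g_i\,\partial/\partial g_i$ corresponds to $(1+\tau_i)\,\partial/\partial\tau_i$. So $v(\partial_if/f)\geq-\rho$ for non-zero $f\in k[\Phi]$, and hence for all $f\in F^\times$. It follows that $v(\dlog h/\dlog g)\geq-n\rho$ for every $p$-basis $h$. Therefore
$$a_v(\omega)\leq v(\omega/\dlog g)+n\rho\leq a_w(\omega)+\eps+n\rho .$$
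Apply \eqref{alpha} to $v$ and let $\eps\to0$.
\end{proof}

\begin{defn}
A \emph{filtration} on a $k$-algebra $T$ is a function $\phi:T\to\R\cup\{\infty\}$, non-negative on $k$, with $\phi(0)=\infty$ and
$$\phi(f+f')\geq\min(\phi(f),\phi(f')),\qquad\phi(ff')\geq\phi(f)+\phi(f').$$
It is a \emph{semivaluation} if the last inequality is always an equality. We put $\hat\phi(f)=\lim\phi(f^l)/l=\sup\phi(f^l)/l$.

Let $\psi_e:T\to T$, for $e\geq1$, be additive maps with $\psi_e(h^qf)=h\psi_e(f)$. We say $\phi$ is \emph{$\alpha$-stable} if $\phi(\psi_ef)\geq\phi(f)/q-\alpha$ for all $e$ and $f$.
\end{defn}

If $\nu$ is a function with $\nu\geq 0$ on $k$, $\nu(0)=\infty$ and $\nu(ff')\geq\nu(f)+\nu(f')$, the filtration \emph{generated} by $\nu$ is
$$\phi(f)=\sup\Big\{\min_i\nu(f_i)\ :\ f=\sum_i f_i\Big\}.$$

The next lemma combines Berkovich's proof of the spectral radius formula \cite[1.2.1, 1.3.1]{Berkovich} with the conductor argument which extends Frobenius splittings to normalisations \cite[\S1.2]{BK}.

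\begin{lem}\label{zorn}
Let $\phi$ be an $\alpha$-stable filtration on $T$, and let $h\in T$ satisfy $\lambda:=\hat\phi(h)<\infty$. Then there is an $\alpha$-stable semivaluation $\xi\geq\phi$ with $\xi(h)=\lambda$.
\end{lem}

\begin{proof}
By Zorn's lemma there is a maximal $\alpha$-stable filtration $\xi\geq\phi$ subject to the constraint $\xi(h^l)\leq l\lambda$ for all $l\geq0$.

We first show $\xi=\hat\xi$. Let $g\in T$ and let $\mu<\hat\xi(g)$ be real. Put
$$\chi(f)=\inf_{l\geq0}\big(\xi(fg^l)-l\mu\big).$$
Then $-\infty<\chi\leq\xi$. Let $\xi'(a)$ be the largest element of $\R\cup\{\infty\}$ such that $\chi(af)\geq\xi'(a)+\chi(f)$ for all $f$. This is a filtration with $\xi'\geq\xi$ and $\xi'(g)\geq\mu$. It satisfies the constraint, because $m\xi'(h^l)+\chi(1)\leq\chi(h^{lm})\leq lm\lambda$ for all $m$. Since $\chi(f^q)\geq(q-1)\xi(f)+\chi(f)\geq q\chi(f)$, we also have
$$\xi(\psi_e(a)fg^l)-l\mu\geq\frac{\xi(af^qg^{ql})-ql\mu}{q}-\alpha\geq\frac{\xi'(a)}{q}+\chi(f)-\alpha .$$
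So $\xi'$ is $\alpha$-stable. By maximality $\xi(g)\geq\mu$. Thus $\xi=\hat\xi$, and in particular $\xi(h)=\lambda$.

For $g$ with $\xi(g)<\infty$, the increasing limit $\xi_g(f)=\lim_l(\xi(fg^l)-l\xi(g))$ is an $\alpha$-stable filtration with $\xi_g\geq\xi$. When $g=h$ it satisfies the constraint, so $\xi_h=\xi$ and $\xi(fh)=\xi(f)+\lambda$ for all $f$. This in turn shows that every $\xi_g$ satisfies the constraint. So $\xi_g=\xi$, which gives $\xi(fg)=\xi(f)+\xi(g)$. That equality is trivial when $\xi(g)=\infty$.
\end{proof}

Now assume $K_X+B$ is abundant with $\kappa\geq1$. Take $D\sim r(K_X+B)$ for a sufficiently divisible $r$, and use the notation of \S\ref{rings}. For a perfect field $\KK\supset k$ write $S_\KK=S\otimes_k\KK$, and let $\deg$ denote the degree in $t$.

\begin{defn}
Let $\alpha\geq0$. A valuation $v$ of $\Frac S_\KK$ is \emph{$\alpha$-admissible} if $v\geq0$ on $S$, and components with respect to $x$ satisfy $v(f_\beta)\geq v(f)/q-\alpha$ for all $f$, $q$ and $\beta$. We allow $v$ to be non-trivial on $\KK$.
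\end{defn}

The following proposition is the only place in the proof of Theorem \ref{abundant} where the hypotheses on $(X,B)$ are used.

\begin{prop}\label{key}
There is a constant $C>0$ with the following property. Let $v_1,v_2$ be $\alpha$-admissible valuations of $\Frac S_\KK$, let $0\leq\eps\leq1$, and let $\phi$ be the filtration on $S_\KK$ generated by $v_1+v_2-\eps\deg$. Let $0\neq\sigma\in S_b$ with $b\geq1$, and let $0<\mu\leq1$. Assume that
\begin{equation}\label{slope}
\limsup_{l\to\infty}\phi(f\sigma^l)/l<b\mu\quad\text{for all non-zero homogeneous }f\in S .
\end{equation}
Then there is a semivaluation $\xi\geq\phi$ on $S$ with $\xi(\sigma)\leq b\mu$ and
$$\xi(u)\leq C(\alpha+1)m\quad\text{for all }m\text{ and all }0\neq u\in S_m .$$
\end{prop}

\begin{proof}
The statement concerns only the graded ring $S$ and its elements $x_i$. So after rescaling $t$ we may take $D=r(K_X+B)$. Fix a $p$-basis $g$ of $F$ and put $a=\dlog g/\omega$, so that $\Tr a=a$. Choose an effective ample Cartier divisor $H$ such that $H\pm D\geq0$, $H-iK_X\geq0$ for $0\leq i<r$, and $a\in H^0(X,H)$. We also require that the affine open set $U=X\setminus\Supp H$ is smooth and that $\omega$ generates $\Omega^n_U$. Put
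$$T=\bigoplus_{j,m\geq0}H^0(X,jH+mD)\,s^jt^m\ \supset\ S .$$

\textit{Step 1}: We extend $\phi$ to a stable filtration on $T_\KK$.
\smallskip

Let $n_e=\rddown{(q-1)/r}$. As $B\geq0$ we have $(1-q)K_X\geq-n_eD-H$. Define an additive map on $F[s^{\pm1},t^{\pm1}]$ by
$$\psi_e(f\,s^{qj-1}t^{qm-n_e})=\Tr^e(f)\,s^jt^m\qquad(f\in F),$$
and by zero in all other bidegrees. Then $\psi_e(h^qf)=h\psi_e(f)$, and $\psi_e(T)\subset T$ by \eqref{trace}. As $\KK$ is perfect, $\psi_e$ extends to $T_\KK$ and to its fraction field with the same linearity.

For $f\in T_\KK$ let $\tilde v_i(f)$ be the supremum of $\min_lv_i(h_l)$ over all expressions $f=\sum h_lf_l$ with $h_l\in\Frac S_\KK$ and $f_l\in T$. This is a filtration. It is non-negative on $T$ and at least $v_i$ on $S_\KK$. For $h\in\Frac S_\KK$ and $f\in T$ we have
$$\psi_e(hf)=\sum_\beta h_\beta\,\psi_e(x^\beta f),$$
so $\tilde v_i$ is $\alpha$-stable. Also $\deg\psi_ef\leq(\deg f)/q+1$. Hence the filtration $\tilde\phi$ generated by $\tilde v_1+\tilde v_2-\eps\deg$ is $\alpha'$-stable, where $\alpha'=2\alpha+1$. It satisfies $\tilde\phi\geq\phi$ on $S_\KK$ and $\tilde\phi\geq-\deg$ on $T$.
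\smallskip

\textit{Step 2}: We construct $\xi$.
\smallskip

Let $f_0\in T$ be non-zero and bihomogeneous. By Lemma \ref{free} there is an $S$-linear map $\ell:T\to S$, raising $\deg$ by a constant $m'$, with $\ell(f_0)\neq0$. Extend it linearly over $\Frac S_\KK$. As $v_i\geq0$ on $S$ we have $v_i(\ell f)\geq\tilde v_i(f)$, and so $\phi(\ell f)\geq\tilde\phi(f)-m'$ for all $f\in T_\KK$. Thus \eqref{slope} gives
\begin{equation}\label{slopeT}
\limsup_l\tilde\phi(f_0\sigma^l)/l<b\mu .
\end{equation}

The element $as^{2q-1}t^{q-n_e}$ lies in $T$, and $\psi_e$ sends it to $as^2t$. So for any $h\in T$, stability gives $\tilde\phi(as^2th)\geq\tilde\phi(h^q)/q-1-\alpha'$. Take $h=s^2t\sigma^l$ with $l$ large. By \eqref{slopeT} with $f_0=as^4t^2$,
$$\lim_{q\to\infty}\tilde\phi(h^q)/q\leq lb\mu-1 .$$
Lemma \ref{zorn} gives an $\alpha'$-stable semivaluation $\xi\geq\tilde\phi$ with $\xi(h)\leq lb\mu-1$. Since $\xi(s)\geq0$ and $\xi(st)\geq-1$, we get $\xi(\sigma)\leq b\mu$, and both $\xi(s)$ and $\xi(st)$ are finite.
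\smallskip

\textit{Step 3}: We bound the log discrepancy of $\xi$.
\smallskip

The semivaluation $\xi$ extends to $T[1/s,1/st]=\OO(U)[s^{\pm1},t^{\pm1}]$ and is still $\alpha'$-stable there. So its restriction $w$ to $\OO(U)$ satisfies
\begin{equation}\label{wtrace}
w(\Tr^ef)\geq\frac{w(f)-\xi(s)-n_e\xi(t)}{q}-\alpha' .
\end{equation}
As $U$ is smooth and affine it is strongly $F$-regular: for $f\neq0$ we have $1\in\Tr^e(f\OO(U))$ for some $e$. Hence $w(f)<\infty$, and $w$ extends to a valuation of $F$. Multiplying by $q$-th powers shows that \eqref{wtrace} holds on $F$. In particular Proposition \ref{approx} applies to $w$.

For any $p$-basis $g'$, the function $f=\dlog g'/\omega$ is fixed by $\Tr$. Letting $e\to\infty$ in \eqref{wtrace} gives $-w(f)\leq\alpha'+\xi(t)/r$. Putting $\delta=\xi(t)-w(D)$, we conclude that $A(w)\leq\alpha'+\delta/r$.

For $0\neq u=ft^m\in S_m$ let $N_u=\Div f+mD\geq0$. Then $\xi(u)=w(N_u)+m\delta$. Taking $u=\sigma$ shows $\delta\leq\mu\leq1$, so $A(w)\leq2\alpha+2$. Now Proposition \ref{approx} gives
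$$\xi(u)\leq m\big(C_0\deg(D)(2\alpha+2)+1\big).\qedhere$$
\end{proof}

\section{A criterion for semi-ampleness}

Let $L$ be a line bundle on a projective variety $W$. Let $Y=\Spec_W\bigoplus_{m\geq0}L^m$ be the total space of $L^{-1}$. For a scheme $V$ over $W$ write $Y_V=Y\times_WV$.

\begin{prop}\label{criterion}
Assume that $k$ is uncountable, that $L$ is nef, and that:
\begin{enumerate}
\item[(a)] if $V\subset W$ is a subvariety of positive dimension and $L|_V$ is not big, then every closed point of $Y_V$ lies on a complete curve in $Y_V$;
\item[(b)] for each closed point $y\in Y$, the union of all connected complete curves through $y$ is contained in a complete closed subset of $Y$.
\end{enumerate}
Then $L$ is semi-ample.
\end{prop}

\begin{proof}
We show that $L$ is semi-ample on every closed subscheme $V\subset W$, by induction on $\dim V$. By Theorem \ref{keel}(1) we may assume $V$ is reduced, and we may assume $\dim V>0$.
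\smallskip

\textit{Step 1}: $L$ is semi-ample on the normalisation $\tilde V$.
\smallskip

Here we may assume $V$ is irreducible. If $L|_V$ is big, use Theorem \ref{keel}(2) and induction. Otherwise we descend $L$ along a family of curves, as in \cite[2.1]{Kawamata} and \cite[3.2]{Waldron}.

By (a) and uncountability, a single flat family of complete geometrically integral curves dominates $Y_V$. These curves are not contracted in $V$. Cut the base by general hyperplanes so that the family is generically finite and dominant over $V$. It does not map into the zero section. Take the closure of the base in the Hilbert scheme of a projective compactification of $Y_V$ over $V$, replace it by a smooth projective alteration $M$ \cite{deJong}, and normalise the family. We get a projective morphism $f:V'\to M$ with connected one dimensional fibres, and a generically finite surjection $V'\to\tilde V$.

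The map to $Y_V$ gives a non-zero section of $L^{-1}$ on the generic fibre of $f$. It has no zeros, because $L$ is nef. Hence $L|_{V'}$ is represented by a vertical divisor $E$. Every vertical prime divisor dominates a prime divisor of $M$. So there is a largest $\Q$-divisor $L_M$ with $E'=E-f^*L_M\geq0$. Over the generic point of a prime divisor of $M$, the divisor $E'$ is nef and has degree zero on the fibre, hence on each component of the fibre. Its support omits some component, and the fibre is connected, so its support omits them all. Thus $L|_{V'}\sim_\Q f^*L_M$.

Take a subvariety of $V'$ which is generically finite and surjective over $M$. Its image in $V$ has dimension less than $\dim V$, so $L$ is semi-ample on it. By Theorem \ref{keel}(3), $L_M$ is semi-ample, and then so is $L|_{\tilde V}$.
\smallskip

\textit{Step 2}: We descend sections from $\tilde V$ to $V$.
\smallskip

Let $\Delta\subset V$ and $\tilde\Delta\subset\tilde V$ be the conductor subschemes. A section on $V$ is the same as a pair of sections on $\tilde V$ and $\Delta$ which agree on $\tilde\Delta$. Let $R_1,R_2,R_3$ be the section rings of $L$ on $\tilde V,\Delta,\tilde\Delta$. By Step 1 and induction, $L$ is semi-ample on these three schemes. So the rings are finitely generated, and the maps from $Y_{\tilde V},Y_\Delta,Y_{\tilde\Delta}$ to their spectra are proper and surjective with connected fibres. The two maps from $\Spec R_3$ to $\Spec(R_1\times R_2)$ are finite. They generate an equivalence relation on $U=\Spec(R_1\times R_2)_{\mathrm{red}}$.

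For a closed point of $U$, the image in $Y$ of the fibre over it is complete and connected. These sets meet for two points coming from the same point of $\Spec R_3$. So by (b), the sets attached to one equivalence class all lie in one complete subset of $Y$. The preimage of that subset in $Y_{\tilde V}\sqcup Y_\Delta$ is complete, so has finite image in the affine scheme $U$. Hence every class of closed points is finite.

The pairs joined by a chain of length at most $i$ form a closed subset $\mathcal R_i\subset U\times U$ which is finite over each factor. The points over which $\mathcal R_i$ and $\mathcal R_{i+1}$ have the same fibre form a constructible set. These sets increase with $i$ and cover $U(k)$. As $k$ is uncountable, one of them is all of $U$. So the equivalence relation is finite.

Let $R\subset R_1\times R_2$ be the graded subring of pairs whose images in $R_3$ differ by a nilpotent. Theorem \ref{quotient} shows that $R_1$ is finite over $R$. So the homogeneous elements of $R$ of positive degree have no common zero on $\tilde V$. Their $q$-th powers agree on $\tilde\Delta$ for large $q$, and so descend to $V$.
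\end{proof}

\section{Proof of main results}

\begin{proof}[Proof of \ref{abundant}]
It is enough to prove that some Veronese subring is finitely generated. This is clear when $\kappa=0$, so assume $\kappa\geq1$. By Lemma \ref{uniform} we may extend $k$ so that it is uncountable. Take $D\sim r(K_X+B)$ and $S$, $Z$, $D_Z$, $d$, $x$, $c$, $m_1$ as in \S\ref{rings}, and take $C$ as in Proposition \ref{key}.

For a valuation $w$ of $F_0$, or of a finite extension of $F_0$, define
$$P(w)=\sup\{-w(h)/m\ :\ m\geq1,\ 0\neq h\in H^0(Z,mD_Z)\}.$$
This is finite because $D_Z$ is bounded above by a Cartier divisor.

\begin{lem}\label{finite}
There are an integer $l_0\geq1$ and a finite set $\Phi\subset F_0^\times$ such that, for every valuation $w$, we have $l_0P(w)=w(h)$ for some $h\in\Phi$.
\end{lem}

\begin{proof}
Let $\KK$ be the perfect closure of $F_0(t)$, and write $\mathbf t$ for $t$ regarded as an element of $\KK$. The generic point of $Z\times\mathbb G_m$ defines a smooth $\KK$-point $\eta$ of $(Z\times\mathbb G_m)_\KK$. Elements of $S_\KK$ are regular at $\eta$, and $f(\eta)=f$ for $f\in S$. The form $dx$ is a generator at $\eta$, so $v_2=\ord_\eta$ is $d$-admissible by \eqref{compbound}.

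Fix an integer $a>C(d+1)m_1+1$, and put
$$E=\bigoplus_{m<(a^d+1)(m_1+1)}S_m,\qquad\mathcal N=\{f\in E\otimes\KK\ :\ v_2(f)\geq a\}.$$
The subspace $\mathcal N$ has codimension at most $a^d$. None of this depends on $w$.

Given a valuation $w$ of $F_0$, extend it to $\KK$ by $\tilde w(\sum h_m\mathbf t^m)=\min(w(h_m)+mP(w))$. Then $\tilde w\geq0$ on $S$, and $\tilde w(\sigma)/\deg\sigma$ is arbitrarily small for suitable homogeneous $\sigma\in S$. Define a valuation $v_1$ of $\Frac S_\KK$ by $v_1(\sum f_i\otimes a_i)=\min\tilde w(a_i)$, for $f_i\in\Frac S$ linearly independent over $k$. It is $0$-admissible, and $\tilde w(f(\eta))\geq v_1(f)$ for $f\in S_\KK$. Let $\bar\KK$ be the residue field of $\tilde w$. Let $\bar{\mathcal N}\subset E\otimes\bar\KK$ be the reduction of $\mathcal N\cap\{v_1\geq0\}$. It has the same codimension as $\mathcal N$.

We claim that $\bar{\mathcal N}$ is not a graded subspace. If it were, it would contain all but at most $a^d$ of the summands of $E$. So it would contain $S_m,\dots,S_{m+m_1}$ for some $m$. Each element of these spaces is then a sum $f'+f''$ with $v_2(f')\geq a$, $v_1(f')\geq0$ and $v_1(f'')>0$. Hence for a large constant $\Lambda$, the filtration $\phi$ generated by $\Lambda v_1+v_2$ is at least $a$ on these finite dimensional spaces. Also $\phi\geq0$ on $S$.

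On the other hand, evaluating a decomposition $f=\sum f_i$ at $\eta$ kills the terms with $v_2(f_i)>0$. This shows that $\phi\leq\Lambda\tilde w$ on $S$. So we can choose $\sigma\in S_b$ satisfying \eqref{slope} with $\mu=1/(m+1)$. Let $\xi$ be given by Proposition \ref{key}. For $q>b$ put $l=\lceil qm/b\rceil$, and expand
$$c^q\sigma^l=\sum_\beta\big(c\,(\sigma^l)_\beta\big)^qx^\beta .$$
By Lemma \ref{test}, each $c\,(\sigma^l)_\beta$ lies in one of $S_m,\dots,S_{m+m_1}$. Therefore
$$qa\leq q\xi(c)+l\xi(\sigma)\leq qC(d+1)m_1+\frac{qm+b}{m+1}.$$
This contradicts the choice of $a$, and proves the claim.

Fix a homogeneous basis of $E$. Translation by $\mathbf t^{-1}\in\mathbb G_m(\KK)$ takes $\eta$ to a point defined over $F_0$. So the Pl\"ucker coordinates of $\mathcal N$ can be written $p_I\mathbf t^{-|I|}$, where $p_I\in F_0$ and $|I|$ is the sum of the degrees of the basis vectors in $I$. Suppose the minimum of $\tilde w$ on these coordinates were attained for only one value of $|I|$. Then $\bar{\mathcal N}$ would be fixed by $\mathbb G_m$, hence graded. So there are $I,I'$ with $|I|\neq|I'|$, $p_Ip_{I'}\neq0$ and
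$$(|I|-|I'|)\,P(w)=w(p_I/p_{I'}).$$
There are only finitely many pairs $I,I'$, and the lemma follows.
\end{proof}

Replace $Z$ by a higher normal projective model on which all ratios of elements of $\Phi$ define morphisms to $\PP^1$. By \cite[4.1]{deJong} there is a generically \'etale alteration $\pi:W\to Z$, with $W$ smooth and projective, on which the zeros and poles of the elements of $\Phi$ lie in a simple normal crossing divisor. Put
$$P_Z=\sum_{\Gamma\subset Z}P(\ord_\Gamma)\,\Gamma,\qquad P_W=\sum_{\Gamma\subset W}P(\ord_\Gamma)\,\Gamma .$$
These are $\Q$-divisors by Lemma \ref{finite}. The pushforward of $P_Z$ to the old model is at most $D_Z$, so $S_m=H^0(Z,mP_Z)t^m$. For $0\neq\sigma=ht^b\in S_b$, let $N_\sigma$ now denote the effective divisor $\Div h+bP_W$ on $W$.

\begin{lem}\label{nef}
The divisor $l_0P_Z$ is Cartier and nef, and $\pi^*P_Z=P_W$. For every closed point $z\in W$,
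\begin{equation}\label{small}
\inf_\sigma\ \mult_z(N_\sigma)/\deg\sigma=0,
\end{equation}
where $\sigma$ runs over non-zero homogeneous elements of $S$ of positive degree.
\end{lem}

\begin{proof}
Take coordinates at $z$ adapted to the normal crossing divisor, and let $w_\gamma$, for $\gamma\in\R^\kappa_{\geq0}$, be the monomial valuations. The function
$$P(w_\gamma)=w_\gamma(P_W)-\inf_\sigma w_\gamma(N_\sigma)/\deg\sigma$$
is convex and lower semicontinuous in $\gamma$. So it is continuous on every line segment in $\R^\kappa_{\geq0}$. For $h,h'\in\Phi$, one of $h/h'$ and $h'/h$ is a monomial with non-negative exponents times a unit at $z$. So the linear functions $w_\gamma(h)$ and $w_\gamma(h')$ either coincide or differ at every point of $\R^\kappa_{>0}$. By Lemma \ref{finite} and continuity, a single $h_z\in\Phi$ satisfies $l_0P(w_\gamma)=w_\gamma(h_z)$ for all $\gamma$.

Taking $\gamma$ on the coordinate axes shows that $l_0P_W=\Div h_z$ near $z$. Taking $\gamma=(1,\dots,1)$ then gives \eqref{small}. By Lemma \ref{mult} this implies that $P_W$ is nef.

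Let $\zeta\in Z$ be a closed point and let $W_\zeta$ be a connected component of $\pi^{-1}(\zeta)$. A ratio of elements of $\Phi$ which is a unit at a point of $W_\zeta$ is a unit at $\zeta$. So by connectedness, $l_0P_W=\Div h$ near $W_\zeta$ for a single $h\in\Phi$. By going down for the finite part of the Stein factorisation of $\pi$, every prime divisor through $\zeta$ is dominated by a prime divisor meeting $W_\zeta$. Thus $l_0P_Z=\Div h$ near $\zeta$, which proves the remaining statements.
\end{proof}

Replace $r$ by $l_0r$, and change $S$, $x$ and $C$ accordingly. Then $S$ is the section ring of the nef and big Cartier divisor $P_Z$. By Theorem \ref{keel}(3), it remains to prove that $L=\OO_W(P_W)$ is semi-ample. We will check the hypotheses of Proposition \ref{criterion}.

Let $Y$ be as in that proposition, with zero section $Y_0$. Let $\bar Y=Y\cup Y_\infty$ be its compactification to a $\PP^1$-bundle over $W$. The divisor $Y_\infty$ has normal bundle $L$, so it is nef. An element $f\in S$ is a regular function on $Y$, and extends to a section of $(\deg f)Y_\infty$. The field $k(Y)$ is finite and separable over $\Frac S$, so $dx$ is a non-zero regular form on $Y$. By \eqref{compbound}, the valuations $\ord_y$ at closed points $y\in Y$ are all $\alpha$-admissible, where $\alpha=d+\max_y\mult_y(\Div dx)$.

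Put $\Lambda=C(\alpha+1)+2$ and fix a closed point $y\in Y$. For an integer $N\geq1$, say that a closed point $y'$ is \emph{$N$-separated} from $y$ if there are $m\geq1$ and $f,f'\in S$ of degree at most $N$ such that
$$0\neq f+f'\in S_m,\qquad\ord_yf\geq\Lambda m,\qquad\ord_{y'}f'\geq\Lambda m .$$

\begin{lem}\label{section}
Suppose $y'\notin Y_0$ is $N$-separated from $y$. For every $\delta>0$ there is $0\neq f\in S$ with
$$\ord_yf>0,\qquad\deg f\leq N\ord_yf,\qquad\ord_{y'}f\leq\delta\ord_yf .$$
\end{lem}

\begin{proof}
We may assume $\delta\leq1$. Let $\phi$ be the filtration on $S$ generated by $\ord_y+\ord_{y'}-\frac1N\deg$. By assumption there is $0\neq u\in S_m$ with $\phi(u)\geq\Lambda m-1>C(\alpha+1)m$. So the conclusion of Proposition \ref{key} fails. Hence \eqref{slope}, with $\mu=1$, fails for every $\sigma$.

As $y'\notin Y_0$, \eqref{small} lets us choose $\sigma\in S_b$ with $\ord_{y'}\sigma<\delta b/4$. There are $0\neq f_0\in S$ and arbitrarily large $l$ for which $f_0\sigma^l=\sum f_i$ with
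$$\ord_yf_i+\ord_{y'}f_i-(\deg f_i)/N\geq bl/2\quad\text{for all }i .$$
For large $l$, some term has $\ord_{y'}f_i\leq\ord_{y'}(f_0\sigma^l)\leq\delta bl/4$. This term satisfies $\ord_yf_i\geq(\deg f_i)/N+bl/4$, so we can take $f=f_i$.
\end{proof}

\begin{lem}\label{complete}
There are $N$ and a complete closed subset $\Sigma\subset Y$ such that every closed point outside $\Sigma$ is $N$-separated from $y$.
\end{lem}

\begin{proof}
The closure of the set of points which are not $N$-separated from $y$ decreases with $N$, so it stabilises. It is therefore enough to prove the following: if $V\subset Y$ is a closed subvariety which is not complete, then for some $N$ a general point of $V$ is $N$-separated from $y$.

By Fujita vanishing \cite{Fujita} and Castelnuovo--Mumford regularity, there is a very ample $H$ on $Z$ such that $H+mP_Z$ is base point free for all $m\geq0$. As $P_Z$ is big we may assume $H\leq m_2P_Z$ for some $m_2\geq1$. Let $j_0$ be a large integer, put $a=\lceil2\Lambda m_2\rceil j_0$, and fix $q\geq a$. Put
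$$T_j=\bigoplus_{m\geq0,\ q\mid m}H^0(Z,jH+mP_Z)\,t^m\ \subset\ H^0(Y,jH).$$
Trivialise $H$ and $P_Z$ locally, so that points of $Y$ are pairs $(z,t_0)$. When $q\mid m$ we have $t^m\equiv t_0^m$ modulo $(t-t_0)^q$. So $\sum h_mt^m\in T_j$ vanishes to order at least $a$ at $(z,t_0)$ exactly when it is killed by the map
$$\sum h_mt^m\longmapsto\sum t_0^mh_m\in\OO_{W,z}/\mathfrak m_z^a .$$
The target has dimension at most $a^\kappa$. Let $\rho_y$ be this map at $y$. Let $\rho:T_j\otimes K\to J$ be this map at the generic point of $V$, regarded as a $K$-point $(z_0,t_0)$ of $Y_K$, where $K=k(V)$. Put
$$r_j=\dim_K\rho(T_j\otimes K),\qquad Q_j=(T_j\otimes K)\big/\big(\ker\rho+(\ker\rho_y)\otimes K\big).$$
We claim that $\dim Q_j\leq r_j-r_{j-1}$.

As $V$ is not complete, $K$ has a discrete absolute value, trivial on $k$, whose centre lies in $Y_\infty$. Let $z\in W$ be a closed point in the image of the centre. Use trivialisations and \'etale coordinates near $z$, and give $J$ the supremum norm in the monomial basis. Then $|t_0|>1$. Jets at $z_0$ of functions regular at $z$ have norm at most $1$, so units at $z$ act on $J$ by isometries. Give $Q_j$ the supremum norm in any basis, and let $\theta:\rho(T_j\otimes K)\to Q_j$ be the quotient map. The image of $T_j$ in $Q_j$ is bounded, because it is a finite dimensional $k$-vector space.

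Choose $f_1,\dots,f_{r_{j-1}}\in T_{j-1}$ with independent images under $\rho$. For $q\mid m$ choose $h_m\in H^0(Z,H+mP_Z)$ not vanishing at $\pi(z)$. Let $J_m$ be the span of the vectors
$$h_m\,\rho(f_i)=t_0^{-m}\rho(h_mt^mf_i).$$
It has dimension $r_{j-1}$. The images of these vectors under $\theta$ tend to zero as $m\to\infty$, and $h_m$ acts isometrically. So the operator norm of $\theta|_{J_m}$ tends to zero. On a fixed complement of $\ker\theta$, the map $\theta$ is bounded below. So for large $m$ the space $J_m$ meets this complement trivially. This gives $r_{j-1}+\dim Q_j\leq r_j$, as claimed.

Since $r_{2j_0}\leq a^\kappa$, there is $j$ with $j_0<j\leq2j_0$ and $\dim Q_j\leq a^\kappa/j_0=O(j_0^{\kappa-1})$. For large $j_0$ this is less than $h^0(Z,jH)$, which is at least $j_0^\kappa/\kappa!$. So some non-zero element of $H^0(Z,jH)\otimes K$ is a sum $f+f'$ with $f\in(\ker\rho_y)\otimes K$ and $f'\in\ker\rho$.

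Specialise this relation at a general closed point $y'\in V$, and multiply by $t^{jm_2}$. As $H\leq m_2P_Z$, this multiplication maps $T_j$ into $S$ and does not decrease orders of vanishing. Since $a\geq\Lambda jm_2$, the point $y'$ is $N$-separated from $y$, with $N$ independent of $y'$.
\end{proof}

Enlarge $\Sigma$ so that it contains $Y_0$. Suppose $y'$ is joined to $y$ by a connected complete curve in $Y$. Each component of this curve has degree zero against $Y_\infty$. Applying Lemma \ref{mult} along a chain of components gives a constant $b'$ with $\ord_yf\leq b'\ord_{y'}f$ for all $0\neq f\in S$. By Lemmas \ref{section} and \ref{complete} this forces $y'\in\Sigma$. So condition (b) of Proposition \ref{criterion} holds.

Now let $V\subset W$ be a subvariety of positive dimension, and suppose $y\in Y_V$ lies on no complete curve in $Y_V$. Every integral curve $\Gamma\subset\bar Y_V$ through $y$ then contains a point $y'\in Y\setminus\Sigma$. Apply Lemma \ref{mult} to the divisor of the section given by Lemma \ref{section}, and let $\delta\to0$. We get
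$$N\,(Y_\infty\cdot\Gamma)\geq\mult_y\Gamma .$$
So the nef divisor $Y_\infty|_{\bar Y_V}$ has Seshadri constant at least $1/N$ at $y$. Hence
$$L^{\dim V}\cdot V=Y_\infty^{\dim V+1}\cdot\bar Y_V>0,$$
and $L|_V$ is big. This is condition (a). Therefore $P_W$ and $P_Z$ are semi-ample, and $S$ is finitely generated.
\end{proof}

\begin{proof}[Proof of \ref{fingen}]
Again we may pass to a Veronese subring, and there is nothing to prove if $\kappa\leq0$. If $\kappa=1$, Lemma \ref{base} identifies $S$ with the section ring of an ample divisor on a curve. When $n\leq4$, the remaining cases have $\kappa\geq n-2$. So by Theorem \ref{abundant} it is enough to show that $K_X+B$ is abundant when $\kappa\geq\max(1,n-2)$. We check condition (2) of Lemma \ref{free}.

Take $f:X'\to Z$ as in the proof of Lemma \ref{base}. Its generic fibre $X'_\eta$ has dimension at most $2$. Let $B'$ be the sum of the birational transform of $B$ and the reduced exceptional divisor of $X'\to X$. By resolution for excellent surfaces, we may choose $X'$ so that $X'_\eta$ is regular and $B'$ has simple normal crossing support on it. As $(X,B)$ is klt, $r(K_{X'}+B')\sim D'$, where $D'-D$ is effective and exceptional over $X$.

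Let $h\in H^0(X'_\eta,mD')$. By \eqref{moves}, every vertical prime divisor of $X'$ lies in a member of some $|m'D|$. So multiplying $h$ by a suitable non-zero element of $H^0(X,m'D)$ puts it in
$$H^0(X',(m+m')D')=H^0(X,(m+m')D)\subset F_0 .$$
Hence $D'|_{X'_\eta}$ is effective of Kodaira dimension zero.

If $\dim X'_\eta\leq1$, this means that $D'|_{X'_\eta}=0$, and so $V_G\subset H^0(X'_\eta,G)$. If $\dim X'_\eta=2$, we use two results for log canonical surfaces over arbitrary fields: the LMMP can be run and terminates \cite{TanakaMMP}, and a nef log canonical divisor is semi-ample \cite{TanakaAb}. They give a birational morphism $\nu:X'_\eta\to X''$ to a normal projective surface with $\nu_*D'\sim_\Q0$. So $\nu$ contracts $D'$, and $V_G\subset H^0(X'',\nu_*G)$. In both cases $V_G$ is finite dimensional over $F_0$.
\end{proof}

\end{document}
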